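\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\title[Hyperbolic models beyond dimension three]{Hyperbolic models of topologically Anosov flows beyond dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a topologically Anosov flow on a closed manifold, transitive or not, is orbitally equivalent to a smooth Anosov flow whenever its stable and unstable ranks are at most two. This covers all such flows in dimension at most four. The bound on the ranks is optimal: there is a transitive topologically Anosov flow with both ranks equal to three that has no smooth Anosov model.
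\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

A continuous flow on a closed manifold is \emph{topologically Anosov} if it is expansive and its stable and unstable sets are the leaves of two transverse foliations that meet along the orbits (Definition~\ref{def:TA}). If these leaves have dimensions $s+1$ and $u+1$, we call $s$ and $u$ the \emph{ranks} and $(s,u)$ the \emph{type} of the flow. Smooth Anosov flows are the basic examples. Others arise from surgery or from group actions on boundaries, and come with no differentiable structure. Following Shannon \cite{Sh}, we call a smooth Anosov flow orbitally equivalent to a given flow a \emph{hyperbolic model} of it.

\begin{question}\label{q}
For which types does every topologically Anosov flow have a hyperbolic model?
\end{question}

Shannon proved that every \emph{transitive} topologically Anosov flow in dimension three has a hyperbolic model, which can be taken to preserve a smooth volume. His method, adapted to pseudo-Anosov flows in \cite{AT}, rests on Birkhoff sections and so needs both transitivity and dimension three. The non-transitive case is raised in \cite{BM,Ia}.

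In dimension four, Fenley, Mann and Potrie \cite{FMP} built topologically Anosov flows of type $(2,1)$ from Cannon--Thurston maps, and disproved Verjovsky's conjecture by smoothing them under a measure-theoretic hypothesis. As in the work of Cawley \cite{Ca} and Asaoka \cite{As}, a measure provides the coordinate in the direction of rank one. Their direction of rank two is smooth from the outset. We know of no earlier general result above dimension three.

\begin{thmA}
Every topologically Anosov flow of type $(s,u)$ with $s,u\le2$ on a closed manifold has a hyperbolic model.
\end{thmA}

No transitivity or orientability is assumed, and the manifold need not come with a smooth structure. The theorem covers all flows in dimensions three and four, and those of type $(2,2)$ in dimension five. In dimension four it gives the full conclusion of Shannon's theorem.

\begin{cor}
Every topologically Anosov flow on a closed $4$-manifold is transitive, and has a hyperbolic model preserving an ergodic smooth volume.
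\end{cor}

Indeed, the model given by Theorem A has codimension one. Such Anosov flows are transitive in dimension at least four \cite{Ve}, and are then orbitally equivalent to smooth volume-preserving Anosov flows \cite{As}, which are ergodic. In particular, the measure hypothesis of \cite[Theorem 1.2]{FMP} can be dropped for hyperbolic $3$-manifolds.

The number two in Theorem A cannot be increased.

\begin{thmB}
There is a transitive topologically Anosov flow of type $(3,3)$ on a closed $7$-manifold that is not orbitally equivalent to the flow of any $C^1$ Anosov vector field.
\end{thmB}

\begin{rem}
We do not decide Question~\ref{q} for the other types. In particular, the least dimension of a flow with no hyperbolic model is $5$, $6$ or $7$, and we do not know which.
\end{rem}

\subsubsection*{Smoothing one foliation at a time}
In rank two a measure no longer gives coordinates, and holonomy cannot be expected to be differentiable. We instead construct smooth structures along the leaves of each foliation separately, with only continuous dependence on the leaf.

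\smallskip\noindent\textbf{Sketch of proof of Theorem A:}
\begin{enumerate}[(i)]
\item After a time change the flow has strong stable and unstable foliations.
\item Between two leaves of dimension at most two, a homeomorphism that makes unit balls very small can be replaced by a diffeomorphism with small derivative. This gives a contracting vector field on each single weak stable leaf.
\item We patch these fields by a partition of unity whose transition zones are rarely visited by any orbit. The result is a leafwise smooth structure contracted by the flow.
\item We push the stable structure far forward in time and the unstable one far backward. Their local products then form an almost smooth atlas, which can be corrected to a smooth manifold with an Anosov flow. This step works in all ranks.
\end{enumerate}

\subsubsection*{The obstruction in rank three}
Bing's nested solid tori \cite{Bi} can be shrunk to points, but not exponentially fast. This slowness also underlies the work of Freedman and Starbird on Bing's involution \cite{FS}. We start from a free group acting on $S^3$ with Bing's Cantor set as limit set, an action of the kind considered by Freedman \cite{Fr}. Using Davis's reflection trick \cite{Da}, we enlarge it to a hyperbolic group with boundary $S^3$. A hyperbolic model of the geodesic flow of this group would shrink the tori exponentially.

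\subsection*{Description of the content}
Section~\ref{s:prelim} contains the definitions and step (i). Steps (ii) and (iii) occupy Section~\ref{s:leaf}, and Theorem A is completed in Section~\ref{s:model}. Theorem B is proved in Section~\ref{s:B}, which can be read directly after Definition~\ref{def:TA}.

\section{Preliminaries.}\label{s:prelim}

\subsection{Topologically Anosov flows.}
Throughout, $M$ is a closed connected topological manifold with a distance $d$, and $\phi$ is a continuous flow on $M$ without fixed points. Smooth means $C^\infty$. An \emph{orbital equivalence} is a homeomorphism taking oriented orbits to oriented orbits. A point $q$ \emph{$\varepsilon$-follows} $p$ on an interval $I\ni0$ if $d(\phi_tp,\phi_{a(t)}q)\le\varepsilon$ for all $t\in I$, where $a$ is some increasing homeomorphism of $\R$ fixing $0$.

\begin{defn}\label{def:TA}
The flow $\phi$ is \emph{topologically Anosov of type $(s,u)$}, where $s,u\geq1$, if:
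\begin{enumerate}[(i)]
\item $M$ is covered by finitely many flow boxes with coordinates $(y,x,t)\in\R^s\times\R^u\times(-t_0,t_0)$, in which $\phi$ is translation in $t$. The sets $\{x=\mathrm{const}\}$ and $\{y=\mathrm{const}\}$ are the plaques of two foliations of $M$, called \emph{weak stable} and \emph{weak unstable}.
\item For every $\varepsilon>0$ there is $\delta>0$ such that two points joined by a path of diameter less than $\delta$ in a weak stable (resp.\ unstable) leaf $\varepsilon$-follow each other on $[0,\infty)$ (resp.\ $(-\infty,0]$).
\item $\phi$ is \emph{expansive}: for every $\tau>0$ there is $\varepsilon>0$ such that $q$ can $\varepsilon$-follow $p$ on $\R$ only if $q=\phi_tp$ with $|t|<\tau$.
\end{enumerate}
\end{defn}

The flows considered in \cite{Sh} and \cite{FMP} satisfy this definition. An expansive flow has finitely many periodic orbits of period less than a given bound \cite{BW}.

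Let $\Sigma$ be a disjoint union of finitely many compact discs in sections $\{t=0\}$, whose interiors meet every orbit segment of some fixed length. We use two standard compactness consequences of expansivity and of the absence of fixed points (cf.\ \cite{BW}). For small $\varepsilon_0>0$:
\begin{enumerate}
\item[(E1)] If $q$ $3\varepsilon_0$-follows $p$ on an interval of length at least $1$, the reparametrization changes that length by at most one percent.
\item[(E2)] For every $\delta>0$ there is $T$ with the following property. If $p,q$ lie in one disc of $\Sigma$ and $q$ $3\varepsilon_0$-follows $p$ on $[-t-T,t+T]$, then $q$ $\delta$-follows $p$ on $[-t,t]$.
\end{enumerate}

\subsection{Strong foliations.}

\begin{prop}\label{p:strong}
After a continuous time change, the weak stable foliation has a finite atlas of charts $(y,b,x)\in\R^s\times\R\times\R^u$, with $b\circ\phi_t=b+t$ and with coordinate changes locally of the form
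\begin{equation}\label{e:atlas}
(y,b,x)\longmapsto\bigl(H(y,b,x),\ b+\beta(x),\ g(x)\bigr).
\end{equation}
The sets $\{(b,x)=\mathrm{const}\}$ are the plaques of an invariant foliation $\cS$, and the diameters of their images under $\phi_t$ tend to $0$ uniformly as $t\to+\infty$. The same time change gives an analogous foliation $\cU$ for the reversed flow.
\end{prop}

\begin{proof}
We first use Frink's metrization lemma, as is done for expansive homeomorphisms in \cite{Fa}. Put $T_n=(3/2)^nT_0$, and let $V_n$ be the set of pairs in one disc of $\Sigma$ that $\varepsilon_0$-follow each other on $[-T_n,T_n]$. For large $T_0$, (E1) and (E2) show that the $V_n$ form a basis of symmetric neighborhoods of the diagonal, with $V_{n+1}\circ V_{n+1}\circ V_{n+1}\subset V_n$. Frink's lemma gives a compatible distance $D$ on $\Sigma$ with $D\le2^{-n}$ on $V_n$. Thus points of one disc that $\varepsilon_0$-follow each other on $[-T,T]$ are at $D$-distance $O(T^{-\alpha})$, where $\alpha=\log2/\log(3/2)>1$.

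Take a $D$-Lipschitz function $\rho\ge0$, supported in the interior of $\Sigma$, such that $\{\rho>0\}$ meets every orbit segment of some fixed length. Take a continuous compactly supported $\chi\ge0$ on $\R$, of integral one and positive on a long interval. Then
\[
f(p)=\sum_{t:\ \phi_tp\in\Sigma}\rho(\phi_tp)\,\chi(t)
\]
is continuous and positive. Put $c(p,t)=\int_0^tf(\phi_rp)\,dr$. This is a weighted sum of the values of $\rho$ at the crossings of the orbit with $\Sigma$. The weight is $1$ in $[0,t]$ and $0$ outside, except within bounded time of $0$ or $t$, where it is a continuous function of the time differences.

Let $q$ be close to $p$ in a weak stable plaque. By (ii) and (E2), there is a reparametrization $a$ with $d(\phi_tp,\phi_{a(t)}q)\to0$, uniformly in $(p,q)$. Each crossing of $\supp\rho$ by one orbit is paired with a crossing of $\Sigma$ by the other, and a pair at time $t$ is at $D$-distance $O(t^{-\alpha})$. Since $\alpha>1$, the limit
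\[
B(p,q)=\lim_{t\to+\infty}\bigl(c(p,t)-c(q,a(t))\bigr)
\]
exists uniformly and is continuous. It satisfies $B(p,q)+B(q,q')=B(p,q')$ and $B(p,\phi_tp)=c(p,t)$.

Reparametrize so that $c$ becomes the time. In a small flow box put $b=B((0,x,0),\cdot)$ on the plaque with coordinate $x$. Then $(y,b,x)$ is a chart and \eqref{e:atlas} holds. If $B(p,q)=0$, then $d(\phi_tp,\phi_tq)\to0$ uniformly for the new flow. The same function $f$ serves for the unstable foliation.
\end{proof}

We use this parametrization until the end of Section~\ref{s:model}, and call $\cS$ and $\cU$ the \emph{strong} foliations. Every compact subset of a strong stable leaf is eventually carried into a plaque. So the leaf is an increasing union of open discs, and is homeomorphic to $\R^s$. The weak stable leaf $W(p)$ is covered by $\R\times\cS(p)$ through $(t,q)\mapsto\phi_tq$. This covering is trivial unless some $\phi_P$ with $P>0$ preserves $\cS(p)$. In that case $\phi_P$ has a globally attracting fixed point in $\cS(p)$, and $W(p)$ is the leaf of a periodic orbit.

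\subsection{Leafwise smooth structures.}
A \emph{leafwise smooth structure} on a foliation is a foliation atlas whose coordinate changes are smooth along the plaques, with all these derivatives continuous in all variables. Leafwise smooth maps, vector fields and metrics on $M$ are defined in the same way.

\begin{defn}
A \emph{contracting structure} on $\cS$ is a leafwise smooth structure for which the maps $\phi_t$ are leafwise smooth, continuously in $t$, and $\|D\phi_t|_{T\cS}\|\le Ce^{-ct}$ for $t\ge0$, with constants $C,c>0$. A contracting structure on $\cU$ is defined using the reversed flow.
\end{defn}

Call a smooth structure on an open subset of $\R^k\times\R^d$ \emph{sliced} if the projection to $\R^d$ is a submersion. We use smoothing theory in the following form.

\begin{thm}[{Kirby--Siebenmann \cite[Essay V]{KS}}]\label{t:KS}
Let $k\le2$, and let $C\subset C'$ be compact subsets of $\R^k\times\R^d$. Every sliced structure defined near $C$ agrees near $C$ with one defined near $C'$.
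\end{thm}

Indeed, for $k\neq4$ sliced structures are classified, also relatively, by sections of a bundle with fibre $\mathrm{Top}(k)/\mathrm O(k)$. This fibre is contractible for $k\le2$, so one can extend over the cells of a fine product cubulation one at a time.

\begin{lem}\label{l:ref}
If $s\le2$, the atlas \eqref{e:atlas} can be chosen to be a leafwise smooth structure on the weak stable foliation.
\end{lem}

\begin{proof}
We keep the coordinates $(b,x)$ and treat the charts in turn, shrinking them slightly at each step. On the part of the next chart where a structure is already defined, its coordinate changes are smooth in $(y,b)$ and continuous in $x$. Mollifying in $x$, as in the proof that a $C^1$ manifold has a compatible smooth atlas, gives a compatible structure that is sliced over $(b,x)$. Extend it by Theorem~\ref{t:KS} and forget the smoothness in $x$.
\end{proof}

The flow $\phi$ need not be differentiable in this atlas.

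\section{Contracting structures in rank at most two.}\label{s:leaf}

This section is devoted to the following statement.

\begin{thm}\label{t:leaf}
If $s\le2$, then $\cS$ has a contracting structure.
\end{thm}

\subsection{Admissible vector fields.}
Fix the atlas of Lemma~\ref{l:ref} and a leafwise smooth metric. The weak and strong stable leaves then have uniformly bounded geometry. Write $d_\cS$ for the distance in strong leaves. By Proposition~\ref{p:strong}, $\phi_t$ shrinks $d_\cS$-balls of any fixed radius uniformly as $t\to+\infty$. By compactness, for each $R$ there is $R'$ such that, in every weak leaf and in its cover,
\begin{equation}\label{e:balls}
B_W(p,R)\subset\phi_{[-R',R']}\bigl(B_\cS(p,R')\bigr).
\end{equation}

Consider a vector field $X$ on an open subset of $M$, of a weak stable leaf, or of its cover. We call $X$ \emph{admissible} if it is tangent to the weak stable leaves, leafwise smooth, and satisfies $db(X)=1$. This is a convex condition, so there is an admissible field $X^0$ on $M$. We denote its flow by $\psi^0$.

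The flow $\psi$ of a bounded admissible field defined on whole leaves maps $\cS(p)$ to $\cS(\phi_tp)$. Moreover
\begin{equation}\label{e:drift}
d_\cS(\psi_tp,\phi_tp)\le R_0\qquad\text{for all }t\ge0,
\end{equation}
where $R_0$ depends only on $\sup|X|$. To see this, cut geodesics into unit pieces to find $T$ with $d_\cS(\phi_Tp,\phi_Tq)\le\frac12d_\cS(p,q)+1$. The bound holds for $t\le T$ by \eqref{e:balls}, and then for all $t$ by induction. Thus admissible fields need not be close to $\phi$ to be useful, and we may average them freely.

An admissible field is \emph{$K$-good} if $|X|+|\nabla X|\le K$ and $\|D\psi_t|_{T\cS}\|\le Ke^{-t/K}$ along every orbit segment of length $t$ in its domain.

Let $X_i$ be $K$-good fields and let $(w_i)$ be a locally finite continuous partition of unity. Suppose that $X_i$ is defined near the closed unit neighborhood of $\supp w_i$ in the weak leaves. Let $\bar w_i$ be the leafwise average of $w_i$ against a fixed smooth kernel of radius less than $1$. The \emph{patched field} is the admissible field $X=\sum\bar w_iX_i$.

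\begin{lem}\label{l:patch}
There are $R$ and $C$, depending only on $K$, with the following property. Suppose $[0,t]$ is cut into $n$ intervals. Suppose that for each of these intervals $I$, apart from some of total length $\ell$, one of the $w_i$ equals $1$ on the $R$-neighborhood of $\phi_I(p)$ in its weak leaf. Then the flow of the patched field satisfies
\[
\log\|D\psi_t|_{T_p\cS}\|\le-t/K+C(n+\ell).
\]
\end{lem}

\begin{proof}
We have $|X|\le K$. Since $\sum|\nabla\bar w_i|$ is bounded in terms of the kernel, $|\nabla X|$ is bounded in terms of $K$. This bounds the growth rate of $D\psi$ on the exceptional intervals. Take $R=R_0+2$. On any other interval $I$, \eqref{e:drift} shows that $X=X_i$ near $\psi_I(p)$, so $I$ contributes at most $\log K-|I|/K$.
\end{proof}

\subsection{Contracting diffeomorphisms between leaves.}
A family of vector fields, diffeomorphisms or isotopies of leaves is \emph{bounded} if its derivatives of each order are uniformly bounded, together with those of the inverse maps. We obtain bounds from a compactness principle in the manner of Tukia and V\"ais\"al\"a \cite{TV}.

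\begin{enumerate}
\item[(BC)] Suppose a construction takes place in a leafwise ball of fixed radius, and its data range over a $C^\infty$-compact set. Suppose also that a solution for one datum gives a solution for all nearby data, after composition with a cut-off of the discrepancy. Then the solutions can be chosen bounded, because finitely many of them suffice.
\end{enumerate}
Bounded data lie in such a compact set, by the compactness of $M$ and the Arzel\`a--Ascoli theorem.

\begin{lem}\label{l:diffeo}
There are $T>0$ and a bounded family of diffeomorphisms $G:S\to\phi_T(S)$, one for each strong stable leaf $S$, such that $\|DG\|\le1/2$ and $G$ is at uniformly bounded distance from $\phi_T$.
\end{lem}

\begin{proof}
If $s=1$, identify the leaves with $\R$ by arclength, and convolve the monotone map $\phi_T$ with a fixed bump function. For large $T$ the derivative is at most $1/2$. It is bounded away from zero because $\phi_{-T}$ is uniformly continuous.

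Let $s=2$ and put $S'=\phi_T(S)$. By bounded geometry there is $\sigma_0$ such that, for all $\sigma\le\sigma_0$, every leaf has a geodesic triangulation with edge lengths comparable to $\sigma$ and angles bounded below, uniformly in $\sigma$. (Take the Delaunay triangulation of a slightly perturbed $\sigma$-net.) Triangulate $S$ at scale $\sigma_0$, and $S'$ at a scale $\sigma\ll\sigma_0$. Let $\mathcal G'\subset S'$ be the trivalent graph dual to the latter triangulation. Below, $C$ is independent of $\sigma$ and $T$.

\emph{Copying the graph.} Choose a small constant $\varepsilon$, and then a much smaller constant $\varepsilon'$, both depending only on the shape of the triangles. Choose $T$ so that $\phi_T$ takes each triangle of $S$ to a set of diameter less than $\varepsilon'\sigma$. For a vertex $v$ of $\mathcal G'$, the edges of the triangles meeting $\phi_{-T}(B(v,\varepsilon\sigma))$ form a connected graph $K_v$. These graphs are pairwise disjoint.

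For an edge $e=vv'$, the triangles meeting $\phi_{-T}(e)$ contain a simple edge path from $K_v$ to $K_{v'}$ that meets them only at its ends. These paths are pairwise disjoint, ends included, because the $\varepsilon'\sigma$-neighborhoods of two edges can meet only inside a ball $B(v,\varepsilon\sigma/2)$. In each $K_v$ join the three ends by a minimal tree. We obtain a copy $\mathcal G$ of $\mathcal G'$ in the $1$-skeleton of $S$. The map $\phi_T$ takes each edge of $\mathcal G$ into the $2\varepsilon\sigma$-neighborhood of the corresponding edge of $\mathcal G'$. In particular it matches the cyclic orders at the vertices.

\emph{Thickening.} The graph $\mathcal G'$ has a smooth ribbon neighborhood $\mathcal N'$ of width comparable to $\sigma$. It consists of standard Y-shaped pieces and strips, embedded with bounded distortion at scale $\sigma$. Since $\mathcal G$ lies in the $1$-skeleton of $S$, it has a ribbon neighborhood $\mathcal N$ of the same kind at scale $\sigma_0$, except that its strips may be much longer. Map pieces to pieces, stretching the strips lengthwise. This gives a diffeomorphism $E:\mathcal N'\to\mathcal N$ with
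\[
\|DE^{-1}\|\le C\sigma/\sigma_0 .
\]

Consider the boundary circle of a complementary disc of $\mathcal N'$. Its image under $\phi_TE$ is a Jordan curve that goes once around the same face of $\mathcal G'$, in the same direction. Hence its image under $E$ bounds a disc lying locally on the side opposite to $\mathcal N$. By the Schoenflies theorem, and since diffeomorphisms of the circle extend to the disc, $E$ extends to a local diffeomorphism $S'\to S$. The map $\phi_TE$ moves points by at most $C\sigma$. So $E$ is proper, and is a diffeomorphism. For fixed $\sigma$ and $T$ the edges of $\mathcal G$ have bounded length, so (BC) lets us choose the extensions bounded.

\emph{Compressing the faces.} For any small $\delta$, the disc of radius $2$ has a compactly supported radial diffeomorphism that equals $z\mapsto\delta z$ on the unit disc and has derivative at most $3$. Apply it to each complementary disc of $\mathcal N'$, together with a collar. We get a diffeomorphism $c$ of $S'$ with $\|Dc\|\le C$ everywhere and $\|Dc\|\le C\delta$ off $\mathcal N'$. Put $G=c\circ E^{-1}$. Then $\|DG\|\le C^2\sigma/\sigma_0$ on $\mathcal N$, and $\|DG\|\le C\delta\sup\|DE^{-1}\|$ elsewhere. Choose $\sigma$, then $T$, then $\delta$.
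\end{proof}

\begin{lem}\label{l:isotopy}
Let $D$ range over a bounded family of diffeomorphisms of strong stable leaves, with $d_\cS(Dp,p)$ uniformly bounded. Then the maps $D$ are joined to the identity by a bounded family of isotopies.
\end{lem}

\begin{proof}
For $s=1$ interpolate linearly. Let $s=2$, and let $S$ be the leaf of $D$. For large $\tau$, all the homeomorphisms $h=\phi_\tau D\phi_{-\tau}$ are as close to the identity as we wish. Cover $\phi_\tau(S)$ by small balls $B$ of a fixed radius. Divide them into a bounded number of classes, so that the balls $3B$ of one class are disjoint.

We use the relative deformation theorem of Edwards and Kirby \cite{EK}. Given $\eta>0$, suppose that $h$ is close enough to the identity, and is the identity on the $\eta$-neighborhood of a closed set $A$. Then there is a homeomorphism $h_B$, supported in $3B$ and as close to the identity as required, that equals $h$ on $2B$ and is the identity on the $\eta/2$-neighborhood of $A$.

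A surface homeomorphism that is a diffeomorphism near a closed set can be approximated by diffeomorphisms relative to that set \cite{Mu}. After shrinking $2B$ and $\eta/2$ slightly, we may therefore assume that $D_B=\phi_{-\tau}h_B\phi_\tau$ is a diffeomorphism. If $D'$ is close to $D$, then composing $D_B$ with a cut-off of $D^{-1}D'$ solves the problem for $D'$, again up to a slight shrinking. So (BC) lets us choose the $D_B$ bounded.

Treat the classes in turn. Each time, let $A$ be the union of the closed balls already treated, and replace $D$ by $(\prod_BD_B)^{-1}D$. After the last class $D$ has become the identity. Thus the original $D$ is a product of boundedly many diffeomorphisms, each supported in a disjoint union of discs of bounded diameter. In each disc we use Smale's theorem \cite{Sm} and (BC).
\end{proof}

\subsection{Good fields on a single leaf.}

\begin{prop}\label{p:single}
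There is $K$ such that every weak stable leaf carries a $K$-good field with bounded derivatives of all orders.
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:isotopy} to $D=G\circ\psi^0_{-T}$, with isotopies $D_r$, $0\le r\le1$, that are stationary near both ends. The maps $\psi^0_{t-T}D_{t/T}\psi^0_T$, $0\le t\le T$, define an admissible field on the slab $[0,T]\times S$. It equals $X^0$ near the ends, and its time-$T$ map is $G$. Stacking such slabs gives a $K_0$-good field on the cover $\R\times S$ of every weak leaf, with $K_0$ uniform. This treats the leaves without periodic orbit.

If the leaf contains an orbit of period $P$, stack $\lfloor P/T\rfloor$ slabs and use $X^0$ on the rest of a fundamental domain. Only a bounded factor is lost in each period, so these fields are uniformly good for all large $P$. Finitely many leaves remain, and it suffices to find a good field on each of them, with any constant.

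Let $W$ be the leaf of an orbit $\gamma$ of period $P$. Choose a continuous $\beta:W\to[0,1]$ with compact support and equal to $1$ near $\gamma$. Put
\[
r(q)=\int_0^\infty\bigl(1-\beta(\phi_tq)\bigr)\,dt .
\]
This function is continuous and proper on $W$. It does not increase along $\phi$, and it decreases at unit rate outside a compact set. Its oscillation on strong balls of a fixed radius tends to $0$ at infinity. Indeed, a distant ball is tiny when it reaches a fixed high level of $r$, and the oscillation has not changed on the way.

\emph{Far from $\gamma$.} On the cover of $W$ the function $b$ is globally defined. Let $\tau$ be the deck transformation with $b\circ\tau=b+P$, and let $\tilde X$ be the $K_0$-good field found above. For small $\eta>0$ put $\theta=b+(1-\eta)r$. Then $\theta\circ\tau=\theta+P$, and $\theta$ increases at rate $\eta$ along $\phi$ where $r$ is large. Let $\chi$ equal $1$ on $[\eta,P]$, vanish outside $[0,P+\eta]$, and be affine in between. Patch the fields $\tau^j_*\tilde X$, $j\in\Z$, with the weights $\chi(\theta-jP)$. The result is $\tau$-invariant and descends to $W$. Let $\psi$ be its flow.

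Take $R$ from Lemma~\ref{l:patch} and $R'$ from \eqref{e:balls}. Where $r$ is large enough, $\theta$ differs from $\theta(q)$ by at most $(R'+1)\eta$ on $B_W(q,R)$. So, in that region, Lemma~\ref{l:patch} applies with $n+\ell\le C'(\eta t/P+1)$, where $C'$ is independent of $\eta$. Fix $\eta$ small. Using \eqref{e:drift}, we find $r_1$ and $C''$ such that $\|D\psi_t|_{T\cS}\|\le C''e^{-t/2K_0}$ along all $\psi$-orbit segments in $\{r\ge r_1\}$.

\emph{Near $\gamma$.} Let $S$ be a strong leaf in $W$ and let $g=\psi_P|_S$. By \eqref{e:drift}, $r\circ g-r\to-P$ at infinity. For large $r_2$, take a compact smooth domain in $S$ lying between $\{r\le r_2\}$ and $\{r<r_2+P/2\}$. Then $g$ maps this domain into its interior, and the same is true of the component containing a given large ball. Fill in the holes of that component. We obtain a smooth disc (or interval) $\Delta$ with $g(\Delta)\subset\inte\Delta$ and $S\cap\{r\le r_1+P+1\}\subset\Delta$.

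Choose a radial compression $c$, supported in $\inte\Delta$, with $\|D(cg)\|\le1/2$ on $\Delta$. Insert an isotopy from the identity to $c$ into the field just before $S$, so that the return map becomes $cg$. Apart from a time interval of bounded length, each new orbit consists of a $\psi$-orbit segment in $\{r\ge r_1\}$, followed by an orbit all of whose returns to $S$ lie in $\Delta$. The new field is therefore good.
\end{proof}

\subsection{A partition with few transitions.}
The first part of the next proof is the dimension-lowering argument by which Kasprowski and R\"uping \cite{KR} construct the long thin covers of Bartels, L\"uck and Reich \cite{BLR}.

\begin{lem}\label{l:tents}
There is $N_0$, depending only on $\dim M$, such that for every $L\ge10$ there are finitely many continuous functions $f_i\ge0$ on $M$, with $f_{\max}=\max_if_i\ge3$, satisfying:
\begin{enumerate}[(a)]
\item The set $\phi_{[-L/2,L/2]}(\supp f_i)$ has an open neighborhood $U_i$ with a continuous map $\pi_i$ to a weak stable leaf $W_i$, in its leaf topology, such that $d(\phi_{-m}q,\phi_{-m}\pi_iq)\to0$ uniformly on $U_i$ as $m\to+\infty$.
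\item On each orbit segment of length $L$, the times at which two of the $f_i$ are at least $f_{\max}-2$ are covered by $N_0$ intervals of length $8$.
\end{enumerate}
\end{lem}

\begin{proof}
Call an orbit \emph{short} if it is periodic with period at most $8L$. Work in the interior of $\Sigma$. A \emph{piece} is a relatively compact open subset $V$, contained in a small product neighborhood, such that the flow is injective on $[-4L,4L]\times\overline V$. Every point off the short orbits lies in a piece. A finite family of pieces is \emph{sparse} if every orbit crosses its members at times more than $L$ apart.

\emph{Claim.} Let $C\subset\inte\Sigma$ be compact, of dimension at most $e$, and disjoint from the short orbits. Then there are a sparse family $(V_i)$ and a compact set $C'\subset C$ of dimension at most $e-1$ with $C\setminus C'\subset\bigcup_i\phi_{(-2L,2L)}(V_i)$.

Let $\hat C$ be the set of points of $\Sigma$ whose orbit meets $C$. By the countable sum theorem, $\dim\hat C\le e$. Cover $C$ by finitely many compact sets $O_i'$ contained in pieces $O_i$. We choose $V_i\subset O_i$ inductively, with $\dim(\partial V_i\cap\hat C)\le e-1$. Put $V=\bigcup_{j<i}V_j$, and consider the closed subsets
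\[
A=O_i'\setminus\phi_{(-2L,2L)}(V),\qquad B=(\Sigma\setminus O_i)\cup\bigl(\Sigma\cap\phi_{[-L,L]}(\overline V)\bigr)
\]
of $\Sigma$. The orbit of every point of $H_i=A\cap B$ meets some $\partial V_j$ with $j<i$. Hence $\dim(H_i\cap\hat C)\le e-1$.

In $\Sigma\setminus H_i$ the sets $A$ and $B$ are disjoint. By the separation theorem of dimension theory \cite[\S1.5]{En}, they are separated there by a closed set meeting $\hat C$ in dimension at most $e-1$. Let $V_i$ be the open side containing $A\setminus H_i$. It has the required boundary, and it misses $B$, which gives sparseness. The claim follows with $C'=C\cap\bigcup_iH_i$.

For each short orbit $\gamma$ choose a continuous $\beta_\gamma:M\to[0,1]$ equal to $1$ near $\gamma$. Take the supports very close to the orbits and pairwise disjoint. Put
\[
f_\gamma(p)=\min_{t\in\R}\bigl(|t|/2+4\beta_\gamma(\phi_tp)\bigr).
\]
This function equals $4$ near $\gamma$, is supported in $\supp\beta_\gamma$, and is $\frac12$-Lipschitz along orbits.

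The closure $C_0$ of the set where all $f_\gamma<4$ misses the short orbits. Adding discs to $\Sigma$ if necessary, we have $C_0\subset\phi_{[-1,1]}(C)$ for some $C$ as in the claim. Applying the claim $\dim M$ times gives $\dim M$ sparse families whose sets $\phi_{(-2L,2L)}(V)$ together cover $C$. By compactness, there are continuous compactly supported functions $\rho_V:V\to[0,1]$ such that the sets $\phi_{(-2L,2L)}(\{\rho_V=1\})$ still cover $C$. Give the pieces distinct positive integers $A_V$, and define the \emph{tents}
\[
f_V(\phi_tq)=A_V\max\bigl(0,\ 3L\rho_V(q)-|t|\bigr)\qquad(q\in V,\ |t|<4L),
\]
extended by zero. Our functions are the $f_\gamma$ and the $f_V$. Their maximum is at least $4$.

For (a), project $V$ along strong unstable plaques to one weak stable plaque, and extend this map to $\phi_{(-4L,4L)}(V)$ so that it commutes with the flow. Near $\gamma$, project along strong unstable plaques to the local weak stable manifold of $\gamma$.

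For (b), sparseness shows that an orbit segment of length $L$ meets at most $8\dim M$ tents, counted with multiplicity. Each tent has two affine parts, of slopes $\pm A_V$. Two functions that are at least $f_{\max}-2$ are positive, so at most one of them is an $f_\gamma$. On a common affine part their difference is monotone, with slope at least $1/2$ in absolute value. It therefore lies in $[-2,2]$ for an interval of length at most $8$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:leaf}.}
Let $K$ be given by Proposition~\ref{p:single}. We apply Lemma~\ref{l:tents} with a number $L$ to be fixed below, and then take $m$ large.

\emph{Spreading the fields.} The map $\pi_i^m=\phi_{-m}\pi_i\phi_m:\phi_{-m}(U_i)\to W_i$ moves points by an amount that tends to $0$ as $m\to\infty$. In each chart of the atlas, copy the $K$-good field of $W_i$ from the weak plaque through $\pi_i^m(p)$ to the point $p$, using the coordinates $(y,b)$ of $p$. That plaque is locally constant in $p$, because $\pi_i^m$ is continuous for the leaf topology. Averaging with a fixed leafwise smooth partition of unity gives an admissible field $X_i$ on $\phi_{-m}(U_i)$.

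The coordinate changes depend continuously on $x$ in the $C^\infty$ topology. Hence, in every chart, the $C^1$ distance between $X_i$ and the field it copies tends to $0$ as $m\to\infty$. The same then holds for their flows over a fixed time $T_1$, which we choose with $Ke^{-T_1/K}\le1/4$. For large $m$, the flow of $X_i$ therefore contracts $T\cS$ by $1/2$ in time $T_1$. So $X_i$ is $K'$-good, where $K'$ depends only on $K$.

\emph{Patching.} Take $R$ and $C$ from Lemma~\ref{l:patch} for $K'$, and $R'$ from \eqref{e:balls}. Assume $L>2R'$. Normalize the functions $\max(0,f_i-f_{\max}+1)$ to a partition of unity $(w_i)$, and patch the $X_i$ with the weights $w_i\circ\phi_m$. For large $m$, the map $\phi_m$ takes strong $R'$-balls to tiny sets. So the patched field is defined, by (a), and each $f_i\circ\phi_m$ oscillates by less than $1/2$ on these balls.

Given $p$, remove from $[0,L]$ the times within $R'$ of those described in (b) for the orbit of $\phi_mp$. On each remaining interval $I$, one weight equals $1$ on the $R$-neighborhood of $\phi_I(p)$. Thus Lemma~\ref{l:patch} applies with $n+\ell$ bounded in terms of $N_0$ and $R'$ alone. If $L$ was chosen large enough, the flow $\psi$ of the patched field satisfies $\|D\psi_L|_{T\cS}\|\le1/2$ on all of $M$.

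\emph{Conjugating.} Both $\phi$ and $\psi$ now shrink strong balls of fixed radius uniformly. By \eqref{e:drift}, the limits
\[
h=\lim_{t\to+\infty}\psi_t\phi_{-t},\qquad h'=\lim_{t\to+\infty}\phi_t\psi_{-t}
\]
exist uniformly, and move each point a bounded distance in its strong leaf. They satisfy $h\phi_t=\psi_th$ and $h'\psi_t=\phi_th'$. A map that moves points a bounded distance in their strong leaves and commutes with either flow is the identity. Hence $h'=h^{-1}$. Pulling back the leafwise smooth structure of $\cS$ by $h$ gives a contracting structure for $\phi$.\qed

\section{Construction of the hyperbolic models.}\label{s:model}

\subsection{Proof of Theorem A}
Theorem A follows from Theorem~\ref{t:leaf}, applied to $\phi$ and to the reversed flow, together with the next statement.

\begin{thm}\label{t:combine}
Let $\phi$ be topologically Anosov, of any type. If $\cS$ and $\cU$ have contracting structures, then $\phi$ has a hyperbolic model.
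\end{thm}

The proof occupies the rest of the section. Fix leafwise smooth metrics on $\cS$ and $\cU$, and write $\exp$ for the leafwise exponential maps. The construction depends on a large time $m$. The symbol $o(1)$ denotes quantities tending to $0$ uniformly as $m\to\infty$, and \emph{bounded} means bounded independently of $m$. We often use that smooth maps with bounded derivatives of all orders which are $o(1)$-close in $C^0$ are $o(1)$-close in $C^\infty$ on slightly smaller domains.

\subsection{An almost smooth atlas.}
For nearby $y$ and $x$, let $[y,x]$ be the intersection of the strong unstable plaque of $y$ with the weak stable plaque of $x$. For $p\in M$ define
\[
\kappa_p(v,w,t)=\phi_t\bigl[\phi_m\exp v,\ \phi_{-m}\exp w\bigr],\qquad(v,w,t)\in T_{\phi_{-m}p}\cS\oplus T_{\phi_mp}\cU\oplus\R ,
\]
on a ball of small fixed radius $r_0$. Both points in the bracket are $o(1)$-close to $p$, so $\kappa_p$ is an open embedding for large $m$. Their bracket lies on the strong unstable plaque of the first, and within time $o(1)$ of the strong stable plaque of the second. Hence $z=\kappa_p(v,w,t)$ satisfies
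\begin{equation}\label{e:three}
d(z,\phi_tp)=o(1),\qquad d(\phi_{-m}z,\phi_t\exp v)=o(1),\qquad d(\phi_mz,\phi_t\exp w)=o(1).
\end{equation}
Write $B(a)$ for the ball of radius $ar_0/400$ about the origin.

\begin{lem}\label{l:trans}
If $q\in\kappa_p(B(100))$, then $\kappa_p^{-1}\kappa_q$ is defined on $B(100)$ and is $o(1)$-close to a smooth embedding $F_{pq}$. The maps $F_{pq}$ preserve $\partial_t$ and have bounded derivatives of all orders. For small $r_0$, the derivative of each is within one percent of a linear isometry.
\end{lem}

\begin{proof}
Let $q=\kappa_p(v_0,w_0,t_0)$. By \eqref{e:three}, $\phi_{-m}q$ is $o(1)$-close to $\phi_{t_0}\exp v_0$. Choose a linear isometry $I$ from $T_{\phi_{-m}q}\cS$ to the tangent space at that point, $o(1)$-close to the identity in a foliation chart. Choose $J$ in the same way for $\cU$. Put
\[
F_{pq}(v,w,t)=\bigl(\exp_{\phi_{-m}p}^{-1}\phi_{-t_0}\exp(Iv),\ \ \exp_{\phi_mp}^{-1}\phi_{-t_0}\exp(Jw),\ \ t+t_0\bigr).
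\]
These maps belong to a compact family that does not depend on $m$, and they have the stated properties.

Suppose $\kappa_q(v,w,t)=\kappa_p(v',w',t')$, and apply \eqref{e:three} in both charts. The first estimate gives $t'=t+t_0+o(1)$. The second then shows that $\exp v'$ and $\phi_{-t_0}\exp(Iv)$ are $o(1)$-close, and these two points lie in one plaque. The third does the same for $w'$. So $(v',w',t')=F_{pq}(v,w,t)+o(1)$. Finally, $F_{pq}(B(100))\subset B(300)$. Following rays from the origin, we see that $\kappa_q(B(100))$ cannot leave the image of $\kappa_p$.
\end{proof}

Thus the sets $\kappa_p(B(a))$ overlap like Euclidean balls, up to a few percent. Take a maximal family of points $p_i$ for which the sets $\kappa_{p_i}(B(1/2))$ are disjoint. This family is finite, the sets $\kappa_{p_i}(B(2))$ cover $M$, and boundedly many sets $\kappa_{p_i}(B(4))$ meet any $\kappa_p(B(30))$.

\subsection{Construction of the smooth model.}
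We place $M$ in a Euclidean space and fit a smooth manifold to it, by an averaging of projections of the kind used in \cite{FIKLN}.

\begin{lem}\label{l:fit}
For large $m$ there are a closed smooth manifold $N$ in a Euclidean space, a continuous map $\iota:M\to N$ with $o(1)$-dense image, and smooth, uniformly bi-Lipschitz charts $\bar\kappa_p:B(20)\to N$, such that:
\begin{enumerate}[(a)]
\item $\iota\kappa_p=\bar\kappa_p+o(1)$;
\item $\bar\kappa_p^{-1}\bar\kappa_q=F_{pq}+o(1)$ in $C^\infty$ where defined;
\item if $\iota(p)$ and $\iota(q)$ are $o(1)$-close, then so are $p$ and $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi$ be a radial bump function, equal to $1$ on $B(3)$ and supported in $B(4)$. Define a map $\Phi$ from $M$ to a Euclidean space by the components $(\chi\circ\kappa_{p_i}^{-1})\cdot(1,\kappa_{p_i}^{-1})$. On $B(30)$, the map $\Phi\kappa_p$ has boundedly many nonzero components. Replacing $\kappa_{p_i}^{-1}\kappa_p$ by $F_{pp_i}^{-1}$ in them gives a smooth map $\Phi_p=\Phi\kappa_p+o(1)$ with bounded derivatives.

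Near each point, some component of $\Phi_p$ is $(1,F_{pp_i}^{-1})$. Reading off this component shows that $\Phi_p$ is a uniformly bi-Lipschitz embedding. In the same way, $|\Phi(z)-\Phi(p)|<1/2$ forces $z\in\kappa_p(B(7))$. So, in a ball of fixed radius about $\Phi(p)$, the set $\Phi(M)$ is at Hausdorff distance $o(1)$ from the submanifold $P_p=\Phi_p(B(30))$, which has bounded geometry.

Fix a small $\delta>0$ independent of $m$, and a maximal $\delta$-separated set of points $\Phi(q_j)$. On the ball of radius $4\delta$ about $\Phi(q_j)$, let $\Pi_j$ be the nearest point projection to $P_{q_j}$, and let $Q_j(z)$ be the orthogonal projector onto the normal space at $\Pi_j(z)$. On overlaps, $\Pi_j-\Pi_{j'}$ and $Q_j-Q_{j'}$ are $o(1)$ in $C^\infty$. Use a partition of unity with bounded derivatives to average the $\Pi_j$ to a map $\Pi$. Let $Q$ be the spectral projector of the average of the $Q_j$, for the eigenvalues near $1$. Put
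\[
N=\bigl\{z:\ \operatorname{dist}(z,\Phi(M))<\delta,\ \ Q(z)(z-\Pi(z))=0\bigr\}.
\]

Near $\Phi(q_j)$ the equation is equivalent to $Q_j(z)Q(z)(z-\Pi(z))=0$. In tubular coordinates around $P_{q_j}$, this is a perturbation of the equation $z-\Pi_j(z)=0$ that is $o(1)$ in $C^\infty$. By the implicit function theorem, $N$ is locally a normal graph over $P_{q_j}$ that is $o(1)$ in $C^\infty$. None of these estimates depends on the ambient dimension. In particular $N$ lies within $o(1)$ of $\Phi(M)$, and is a closed manifold. Let $\pi_N$ be the nearest point projection to $N$. Then $\iota=\pi_N\Phi$ and $\bar\kappa_p=\pi_N\Phi_p$ satisfy (a)--(c).
\end{proof}

Average the fields $(\bar\kappa_{p_i})_*\partial_t$ with weights proportional to $\chi\circ\bar\kappa_{p_i}^{-1}$. This gives a smooth vector field $Y$ on $N$. Since the maps $F_{pq}$ preserve $\partial_t$, we have $Y=\partial_t+o(1)$ in $C^\infty$ on $B(10)$, in every chart $\bar\kappa_p$. Let $\psi$ be the flow of $Y$.

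\subsection{Hyperbolicity.}
Fix $T$ such that $D\phi_T$ contracts $T\cS$ by $1/4$ and expands $T\cU$ by $4$. When $q=\phi_{t_0}p$, the isometries $I$ and $J$ in Lemma~\ref{l:trans} can be taken to be the identity. Composing boundedly many such changes of chart gives
\begin{equation}\label{e:timeT}
\bar\kappa_{\phi_Tp}^{-1}\,\psi_T\,\bar\kappa_p(v,w,t)=\bigl(\exp^{-1}\phi_T\exp v,\ \exp^{-1}\phi_T\exp w,\ t\bigr)+o(1)
\end{equation}
in $C^\infty$, on a ball of fixed radius.

Every point of $N$ is $o(1)$-close to the center of some chart. If two charts have $o(1)$-close centers, the derivative of the change of chart there is $o(1)$-close to a block diagonal isometry. Therefore, on $TN/\R Y$, the map $D\psi_T$ sends the cones $\{|v|\le|w|\}$ strictly into themselves and expands their vectors by a factor of at least $2$. The map $D\psi_{-T}$ does the same for the cones $\{|w|\le|v|\}$. By the cone criterion the linear Poincar\'e flow is hyperbolic, so $\psi$ is Anosov \cite[Proposition 1.1]{Do}.

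\subsection{Equivalence with the original flow.}
For $p\in M$, consider the discs $\{t=0\}$ in the charts $\bar\kappa_{\phi_{jT}p}$, $j\in\Z$. By \eqref{e:timeT}, on balls of a small fixed radius the Poincar\'e maps between consecutive discs are $C^1$-close to hyperbolic linear maps, and they move the origin by $o(1)$. The usual contraction argument gives a unique $\psi$-orbit passing successively through all these balls, and it passes within $o(1)$ of their centers.

Let $h_0(p)$ be the point near $\iota(p)$ where this orbit, at its passage with $j=0$, crosses the hyperplane through $\iota(p)$ orthogonal to $Y(\iota(p))$. By uniqueness, $h_0$ is continuous and
\[
h_0(\phi_tp)=\psi_{a(p,t)}h_0(p),
\]
where $a$ is a continuous additive cocycle with $a(p,t)=t+o(1)$ for $|t|\le1$. We make $h_0$ monotone along orbits by the classical averaging trick. Put $A(p)=\int_0^1a(p,r)\,dr=\frac12+o(1)$ and $h(p)=\psi_{A(p)}h_0(p)$. Then
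\[
h(\phi_tp)=\psi_{\bar a(p,t)}h(p),\qquad\bar a(p,t)=\int_0^ta(\phi_rp,1)\,dr ,
\]
and $\bar a(p,\cdot)$ is an increasing homeomorphism of $\R$.

Suppose $h(p)=h(q)$. Then $h(\phi_tp)=h(\phi_{t'}q)$ for an increasing reparametrization $t\mapsto t'$. Since $h=\psi_{1/2}\iota+o(1)$, Lemma~\ref{l:fit}(c) shows that $q$ $o(1)$-follows $p$ on $\R$. By expansivity, $q=\phi_rp$ with $r$ small. The flow $\psi$ has no short periodic orbits, since $Y=\partial_t+o(1)$ in the charts. Hence $\bar a(p,r)=0$ and $q=p$.

So $h$ is injective. By invariance of domain it is a homeomorphism onto a component of $N$, and it is an orbital equivalence. This proves Theorem~\ref{t:combine}, and with it Theorem A.\qed

\section{A flow of type $(3,3)$ without hyperbolic model.}\label{s:B}

\subsection{Bing's tori.}
Let $B_1,B_2,B_3\subset S^3$ be disjoint closed tubular neighborhoods of the Borromean rings. Each is unknotted, so there is a smooth involution $r_i$ of $S^3$ exchanging $B_i$ with the closure of its complement. For a word $w=(i_1,\dots,i_n)$ with consecutive letters distinct, put $T_w=r_{i_1}\cdots r_{i_{n-1}}(B_{i_n})$. Each $T_w$ contains two tori of the next generation, which form its Bing double.

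\begin{thm}\label{t:bing}
\begin{enumerate}[(a)]
\item \textup{(Bing \cite{Bi})} Collapsing each component of $\bigcap_n\bigcup_{|w|=n}T_w$ to a point gives a $3$-sphere $Z$. For each $n$, some homeomorphism $S^3\to Z$ agrees with the quotient map outside the tori with $|w|=n$.
\item \textup{(Ancel--Starbird \cite{AS}; see also \cite{KP})} Let $2k$ disjoint locally flat meridian discs of $T_w$ be assigned alternately to two sets $A$ and $B$. Then one of the tori $k-1$ generations below $T_w$ meets both $A$ and $B$.
\end{enumerate}
\end{thm}

From now on we view the tori in $Z$. The $r_i$ act on $Z$ and generate $\Z/2*\Z/2*\Z/2$. Let $F$ be the free subgroup of words of even length. The tori nest down to a Cantor set $\Lambda\cong\partial F$. On $\Omega=Z\setminus\Lambda$ the group $F$ acts smoothly, freely, properly and cocompactly. Moreover,
\begin{equation}\label{e:conv}
g_n(C)\to\xi\quad\text{whenever $C\subset\Omega$ is compact and }g_n\to\xi\in\partial F .
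\end{equation}
Given two cocompact $F$-spaces compactified by $\partial F$ as in \eqref{e:conv}, any equivariant homeomorphism between them extends by the identity of $\partial F$.

\subsection{The reflection group.}
Every $3$-dimensional simplicial complex has a flag subdivision without chordless $4$-cycles \cite{PS}. Take such a triangulation of $\Omega/F$, and let $K$ be its lift to $\Omega$, which has the same two properties. Color the vertices of $K$ by their $F$-orbits, with colors $1,\dots,J$. Adjacent vertices have different colors. Let $W$ be the right-angled Coxeter group with nerve $K$ and generators $s_v$, and put
\[
\Gamma=W\rtimes F .
\]

\begin{lem}
The group $\Gamma$ is hyperbolic, and $F$ is quasiconvex in it. Some torsion-free subgroup $\Gamma'$ of finite index contains $F$.
\end{lem}

\begin{proof}
The Davis complex of $W$ is a finite-dimensional CAT(0) cube complex. It is Gromov hyperbolic because $K$ has no chordless $4$-cycle \cite{Gr,Da}. The group $\Gamma$ acts on its $1$-skeleton with finitely many orbits of edges, finite edge stabilizers, and vertex stabilizers conjugate to $F$. Each edge lies in finitely many squares, and each embedded circuit of length $n$ bounds a disc made of $O(n^2)$ squares. So each edge lies in finitely many such circuits. Hence $\Gamma$ is hyperbolic relative to $F$ \cite{Bo}, and it is hyperbolic because $F$ is \cite{Os}.

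The subgroup $F$ is a retract, so it is quasiconvex. The colors define a homomorphism $\Gamma\to(\Z/2)^J$ that kills $F$ and is injective on finite subgroups. Let $\Gamma'$ be its kernel.
\end{proof}

Let $D_v\subset\Omega$ be the $3$-cell dual to the vertex $v$. Form $Y=(W\times\Omega)/\!\sim$, where $(g,x)\sim(gs_v,x)$ for $x\in D_v$, and give it the simplicial length metric. The group $\Gamma$ acts properly and cocompactly on $Y$. So $Y$ has a Gromov compactification $\overline Y=Y\cup\partial\Gamma$, in which all closures below are taken. We identify $\Lambda$ with the limit set of $F$. By quasiconvexity, $F$ acts properly and cocompactly on $\overline Y\setminus\Lambda$, and \eqref{e:conv} holds there \cite{Sw}.

A \emph{wall} is the fixed set in $Y$ of a conjugate of some $s_v$. It has the color of $v$, and it cuts $Y$ into two closed \emph{halves}. Walls correspond to hyperplanes of the Davis complex, and two walls meet exactly when the hyperplanes cross. Distinct walls of one color are disjoint. Let $W_j$ be generated by the $s_v$ of color at most $j$, and put $Y_j=W_j\cdot\Omega\subset Y$.

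\begin{lem}\label{l:walls}
\begin{enumerate}[(a)]
\item The halves that miss a given base point form a null family in $\overline Y$, meaning that their diameters tend to $0$.
\item The closures of the two halves of a wall $P$ meet in $\overline P$.
\item Disjoint walls have disjoint closures. If $P$ misses $Y_j$, then $\overline P$ misses $\overline Y_j$.
\item The closure of a wall misses every translate of $\Lambda$.
\item Walls that meet pairwise, and all meet $Y_j$, have a common point in $Y_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Folding retracts $Y$ onto a half without increasing distances, so halves are uniformly quasiconvex. Since the walls form a locally finite family, (a) follows. If two sequences in opposite halves converge to $\xi\in\partial\Gamma$, the geodesics joining them meet $P$ in points converging to $\xi$. This is (b).

The reflections $\rho,\rho'$ in two disjoint walls have a product of infinite order. A common limit point of the walls would be one of the two fixed points of $\rho\rho'$, and would be fixed by $\rho$. But $\rho$ inverts $\rho\rho'$, so it exchanges those two points. If $P$ misses $Y_j$, the carrier of its hyperplane is disjoint from the convex subcomplex spanned by $W_j$. A hyperplane separates them, so a wall disjoint from $P$ separates $P$ from $Y_j$. With (b), this proves (c).

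An element of $F\cap\rho F\rho$ commutes with $\rho$. It therefore preserves the finite set of generators occurring in $\rho$, and is trivial. Quasiconvex subgroups with trivial intersection have disjoint limit sets \cite{Sw}. So $\rho$ fixes no point of $\Lambda$, which gives (d). Finally, (e) is the Helly property for convex subcomplexes, together with the flag condition.
\end{proof}

\subsection{The boundary is a sphere.}

\begin{prop}\label{p:sphere}
There is an $F$-equivariant homeomorphism $\partial\Gamma\to Z$.
\end{prop}

We add one color at a time. Each step produces a tree of spheres, as in the theory of trees of manifolds \cite{Swi}. A \emph{near-homeomorphism} is a uniform limit of homeomorphisms. We use three classical theorems; see also \cite{Dav}.
\begin{itemize}
\item (Bean \cite{Be}.) In $S^3$, collapsing a null family of disjoint compact sets, each starlike in some chart, is a near-homeomorphism. The shrinking is done along the rays of these charts, arbitrarily near the sets.
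\item (Brown \cite{Br}.) An inverse limit of compact metric spaces whose bonding maps are near-homeomorphisms projects to its first term by a near-homeomorphism.
\item (Armentrout \cite{Ar}.) A surjection between closed $3$-manifolds with cellular point preimages is a near-homeomorphism.
\end{itemize}
Say that a near-homeomorphism \emph{respects} finitely many closed sets if the approximating homeomorphisms can be chosen to carry each of them onto its image. In the first two theorems, the homeomorphisms are obtained as uniform limits from compositions of the given ones. So Bean's map respects closed sets that are unions of rays near each collapsed set, and Brown's map respects closed sets whose images are respected by all the bonding maps.

\begin{proof}[Proof of Proposition~\ref{p:sphere}]
Let $Z_j\subset\overline Y_j$ consist of the limit set of $Y_j$ and the points of $Y_j$ that lie on a wall of color greater than $j$. Then $Z_J=\partial\Gamma$, and $Z_0=\Omega\cup\Lambda$ is equivariantly homeomorphic to $Z$ by \eqref{e:conv}. A \emph{face} of $Z_j$ is a set $\overline P\cap Z_j$, where $P$ is a wall of color greater than $j$ that meets $Y_j$. By Lemma~\ref{l:walls}(c,e), two faces meet exactly when their walls do.

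Call a space with $k\le4$ marked closed subsets \emph{standard} if it is homeomorphic to the boundary of $\{x\in\R^4:|x|\le1,\ x_1,\dots,x_k\ge0\}$, marked by the sets $\{x_i=0\}$. We prove the following by induction on $j$:
\begin{center}
\emph{$Z_j$, marked by any family of pairwise intersecting faces, is standard.}
\end{center}
The empty family is allowed, so this includes $Z_j\cong S^3$. For $j=0$ the marked faces are the cells dual to the vertices of a simplex. Their union is a piecewise linear ball in $\Omega$ with the standard pattern, and its complement in $Z_0$ is a ball by the generalized Schoenflies theorem.

\emph{Two properties of a standard space.} Single out the face $D=\{x_k=0\}$, and write $x'$ for the other three coordinates. First, the complement of $\inte D$ is a cone over $\partial D$, with apex at $x_k=1$, and the other faces are subcones.

Second, $D$ is starlike in a chart in which the other faces are unions of rays. Indeed, the complement of the apex is homeomorphic, with its faces, to the boundary of
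\[
\bigl\{x_1,\dots,x_{k-1}\ge0,\ \ x_k\ge\max(0,|x'|-1)\bigr\}.
\]
Subtracting $\max(0,|x'|-1)$ from $x_k$ takes this to the boundary of an orthant, which is a cone homeomorphic to $\R^3$. There $D$ is the part of $\{x_k=0\}$ with $|x'|\le1$, and the other faces are the cones $\{x_i=0\}$.

\emph{The tree.} Assume the statement for $j-1$. The walls of color $j$ cut $Y_j$ into translates $Y^a$ of $Y_{j-1}$, indexed by the vertices $a$ of a tree. Let $Z^a$ be the corresponding translates of $Z_{j-1}$. An edge $e=aa'$ corresponds to a wall $P_e$, whose reflection exchanges $Z^a$ and $Z^{a'}$ and fixes their common face $D_e$.

The interior of $D_e$ in $Z^a$ consists of the points of $P_e\cap Y^a$ that lie on no wall of color greater than $j$. For points of $Y$ this is clear from the dual cells. A point at infinity is not interior, by Lemma~\ref{l:walls}(d), because translates of $\Lambda$ are dense in the limit set of $Y^a$. Hence
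\[
Z_j\cap\overline{Y^a}=Z^a\setminus\textstyle\bigcup_{e\ni a}\inte D_e .
\]

Mark a family of pairwise intersecting faces of $Z_j$. By Lemma~\ref{l:walls}(e), their walls meet in some $Y^{a_0}$. Take $a_0$ as the root of the tree. For an edge $e$, the \emph{branch} beyond $e$ is the intersection of $Z_j$ with the closure of the half of $P_e$ away from the root. For a finite subtree $\mathcal A$ containing $a_0$, let $Q_{\mathcal A}$ be obtained from $Z_j$ by collapsing the branch beyond each edge that leaves $\mathcal A$.

By Lemma~\ref{l:walls}(a--c), these branches are disjoint and form a null family. Thus $Q_{\mathcal A}$ is the connected sum of the $Z^a$, $a\in\mathcal A$, along the faces of the edges of $\mathcal A$, with all the other faces $D_e$ collapsed. Moreover $Z_j$ is the inverse limit of the $Q_{\mathcal A}$, as we exhaust the tree by adding one vertex at a time. By (b), (c) and (e), a marked face that meets the branch beyond $e$ also meets $D_e$. So its image in $Q_{\mathcal A}$ is the union of the images of the faces that its wall defines in the $Z^a$, $a\in\mathcal A$.

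\emph{The inductive step.} Mark any pairwise intersecting faces in some $Z^a$, and let $D_e$ be an unmarked face of color $j$. Then $D_e$ and the marked faces that meet it again intersect pairwise. By the inductive hypothesis and the second property, $D_e$ is starlike in a chart adapted to the marked faces. By Bean's theorem, collapsing any set of unmarked faces of color $j$ is a near-homeomorphism that respects the marked faces. In particular $Q_{\{a_0\}}$ is standard.

Now add to $\mathcal A$ a vertex $a'$, along an edge $e=aa'$. In both $Z^a$ and $Z^{a'}$, mark $D_e$ together with those originally marked faces that meet it. No other originally marked face meets $Z^{a'}$. By the previous paragraph, both spaces remain standard when their other faces of color $j$ are collapsed. The first property then shows that $Q_{\mathcal A\cup\{a'\}}\to Q_{\mathcal A}$ collapses a cone over $\partial D_e$ that has an outer collar, and that the marked faces follow the lines of the cone and the collar. Shrinking along these lines shows that this map is a near-homeomorphism respecting the marked faces. By Brown's theorem, so is $Z_j\to Q_{\{a_0\}}$. This completes the induction.

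\emph{Equivariance.} Take no marked faces and $Y^{a_0}=Y_{j-1}$. The maps $Z_j\to Q_{\{a_0\}}\leftarrow Z_{j-1}$ are $F$-equivariant near-homeomorphisms of $3$-spheres, so their point preimages are cellular. They are one-to-one over $\Lambda$, by Lemma~\ref{l:walls}(b,d). Remove $\Lambda$ and divide by $F$. We get maps between closed $3$-manifolds, which are near-homeomorphisms by Armentrout's theorem. Close approximations lift to equivariant homeomorphisms, and these give $Z_j\cong Z_{j-1}$ equivariantly, by \eqref{e:conv}.
\end{proof}

\subsection{Proof of Theorem B}
Identify $\partial\Gamma$ with $Z$, and let $Z^{(2)}$ be the set of pairs $(\xi,\eta)$ of distinct points. We use the geodesic flow of Gromov \cite{Gr}, in the form given by Mineyev \cite[Theorem 60]{Mi}. The group $\Gamma$ acts properly and cocompactly on $\tilde M=Z^{(2)}\times\R$, covering its action on $Z^{(2)}$ and commuting with the translation flow. For an invariant metric quasi-isometric to $\Gamma$, the orbit over $(\xi,\eta)$ is a geodesic from $\xi$ to $\eta$, and nearby orbits with a common end converge to each other uniformly.

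The quotient $M=\tilde M/\Gamma'$ is a closed $7$-manifold. Its flow satisfies (i) and (ii) of Definition~\ref{def:TA} with type $(3,3)$, the weak stable leaves being given by $\eta=\mathrm{const}$. It is expansive, because lifted orbits that stay close have the same ends. It is transitive, because $\Gamma'$ has a dense orbit in $Z^{(2)}$.

Suppose that, for some smooth structure on $M$, a $C^1$ Anosov vector field has the same oriented orbits. Lift its flow $\psi$ to $\tilde M$. The end $\eta$ is constant on its weak stable leaves, and $\xi$ is constant on its weak unstable leaves. By a dimension count and invariance of domain, its weak stable leaves are exactly the sets $\eta=\mathrm{const}$.

There are no periodic orbits in $\tilde M$. So the strong stable leaf of $z=(\xi,\eta,t)$ meets each orbit of its weak leaf exactly once, and is thereby identified with $Z\setminus\{\eta\}$. Let $d_z$ be the resulting Riemannian distance on $Z\setminus\{\eta\}$. These distances are equivariant under $\Gamma'$, and
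\begin{equation}\label{e:contr}
d_{\psi_tz}\le Ce^{-ct}d_z\qquad(t\ge0).
\end{equation}
Here and below, $C$ and $c$ denote varying positive constants. By compactness and the continuity of the strong stable foliation,
\begin{equation}\label{e:unif}
1/C\le\operatorname{diam}_{d_z}B_i\le C\qquad\text{for }z\in B_i\times B_{i'}\times\{0\},\ i\neq i'.
\end{equation}

Fix $\eta\in B_3$. Let $w=(1,i_2,\dots,i_n)$ with $n\ge3$ odd, and let $g=r_1r_{i_2}\cdots r_{i_{n-1}}\in F$. Then $g^{-1}T_w=B_{i_n}$ and $g^{-1}\eta\in B_{i_{n-1}}$. Choose $\xi\in T_w$ and put
\[
z=(\xi,\eta,0),\qquad z'=g\cdot(g^{-1}\xi,g^{-1}\eta,0).
\]
By \eqref{e:unif}, the $d_{z'}$-diameter of $T_w$ lies between $1/C$ and $C$, and its $d_z$-diameter is at most $C$.

We have $z=\psi_tz'$ for some $t$. The points $z$ and $g^{-1}z'$ lie in a fixed compact set, and $F$ is quasiconvex, so $|t|\ge cn-C$. If $t$ were very negative, \eqref{e:contr} would make the $d_{z'}$-diameter of $T_w$ smaller than $1/C$. Thus $t\ge cn-C$, and the $d_z$-diameter of $T_w$ is at most $Ce^{-cn}$. The strong leaves through the points of $B_1\times\{\eta\}\times\{0\}$ differ by bounded times. So, for one fixed point $z_0$ of this set,
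\begin{equation}\label{e:fast}
\operatorname{diam}_{d_{z_0}}T_w\le Ce^{-c|w|}\qquad\text{for all }T_w\subset B_1 .
\end{equation}

On the other hand, $B_1$ is a tame solid torus in the strong stable leaf of $z_0$, which is a differentiable $3$-manifold. By Moise's theorem, a homeomorphism supported near $\partial B_1$ carries it to a smooth solid torus, without moving the smaller tori. In that torus we can place $2k$ meridian discs at mutual $d_{z_0}$-distance at least $c/k$. By Theorem~\ref{t:bing}(b), some $T_w\subset B_1$ with $|w|=k$ has diameter at least $c/k$. For large $k$ this contradicts \eqref{e:fast}.\qed

\end{document}
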